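# Hilbert schemes of locally Cohen–Macaulay space curves are usually disconnected

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_{d,g}$ be the Hilbert scheme of locally Cohen–Macaulay curves of degree $d$ and arithmetic genus $g$ in $\mathbb P^3$. Martin-Deschamps and Perrin, and Hartshorne, asked whether $H_{d,g}$ is always connected. We show that in characteristic zero it is not. There is a constant $d_0$ such that $H_{d,g}$ is disconnected whenever $d\ge d_0$ and $g\le\binom{d-d_0}{2}$. This bound on the genus is optimal up to the value of $d_0$.

## 1. Introduction

A *curve* is a closed subscheme of $\mathbb P^3$ of pure dimension one without embedded points. The curves of degree $d$ and arithmetic genus $g$ form an open subscheme $H_{d,g}$ of the Hilbert scheme. Non-planar curves exist exactly when $d\ge2$ and $g\le\binom{d-2}{2}$, except for $(d,g)=(2,0)$.

The full Hilbert scheme is connected by Hartshorne's theorem [H2], but the proof passes through schemes with embedded and isolated points. The locus of smooth curves can be disconnected. Whether $H_{d,g}$ is always connected was first asked by Martin-Deschamps and Perrin [MDP]. The question was taken up by Hartshorne [H3, H4] and is Question 1 of [NS]. The best previous results were all positive.

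* $H_{d,g}$ is connected for $d\le4$ (Nollet [N1], Nollet–Schlesinger [NS]).
* $H_{d,g}$ is connected for $g\ge\binom{d-3}{2}-1$ (Nollet [N2], Aït-Amrane [A], Sabadini [S]).
* For all $d$ and $g$, a single connected component contains all arithmetically Cohen–Macaulay curves (Hartshorne [H3]), all curves on smooth quadrics (Lella–Schlesinger [LS]), and all smooth irreducible curves (Hartshorne–Lella–Schlesinger [HLS]).

We answer the question in the negative.

**Theorem.** *Work over an algebraically closed field of characteristic zero. There is an integer $d_0$ such that $H_{d,g}$ is disconnected whenever*
$$d\ge d_0\qquad\text{and}\qquad g\le\binom{d-d_0}{2}.$$
*Given any integer $t\ge1$, one can choose $d_0$ so that in this range $H_{d,g}$ has at least $\big(2+\binom{d-d_0}{2}-g\big)^t$ connected components.*

For large $d$ this covers every negative genus, and all but $O(d)$ of the roughly $d^2/2$ possible non-negative genera. By the second result listed above, the bound on $g$ can be improved only by lowering $d_0$. Our $d_0$ is large, and we have not tried to optimize it.

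**Outline.** The starting point is the case of two skew lines, studied by Chen, Coskun and Nollet [CCN]. When two skew lines collide, they either acquire an embedded point or become a double line of genus $-1$. Double lines of smaller genus do not deform to reduced curves at all.

We show that sufficiently negative double lines also persist inside a larger curve, together with their incidences. Doubling some of the lines of a rigid configuration therefore gives an *open* subset of $H_{d,g}$. The use of incidence configurations is in the spirit of Mnëv and Vakil [V].

The main point is to make this subset *closed*. Every degeneration of the configuration under $\mathrm{PGL}_4$ must create an embedded point, however the double structures vary. We play two features against each other.

* Many skew lines on a quadric, the test case proposed in [H4], can avoid embedded points only if space is flattened much faster in one direction than in the others. This is what the weights $(d,2,1,1)$ of [LS, HLS] do.
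* A point through which many general lines pass forbids such flattening.

Finally, we attach a plane curve to reach the stated range of $d$ and $g$. The configuration is described in §2 and constructed in §7.

**Conventions.** Since $H_{d,g}$ is defined over $\mathbb Q$, we may work over $\mathbb C$. Put $R=\mathbb C[[s]]$ and $K=\mathbb C((s))$, with valuation $\operatorname{val}$. *Base change* means replacing $s$ by a root of $s$. An object over $R$ or $K$ is *constant* if it is defined over $\mathbb C$.

A *family* is a closed subscheme $\mathbf C\subset\mathbb P^3_R$, flat over $R$, whose special fibre is a curve. It is the closure of its generic fibre $C_K$, which is also a curve. A constructible subset of $H_{d,g}$ is closed (respectively open) if it is stable under specialization (respectively generization) in families.

## 2. The configuration and the curves

**Proposition 2.1.** *There are a plane $\Pi$ and a finite set of lines in $\mathbb P^3$, each coloured red or blue, with the following properties. Write $A=A_1\cup\dots\cup A_k$ for the union of the red lines and $B$ for the union of the blue lines. The number $k$ can be taken arbitrarily large.*

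**(C1)** *The red lines are pairwise disjoint. The connected components of $B$ are single lines, called isolated, and five cones $V_1,\dots,V_5$ with vertices $q_1,\dots,q_5\notin A$.*

* *Each of $V_1,V_2,V_3$ is the cone over six points of $\mathbb P^2$, not on a conic and with no three collinear. The points $q_1,q_2,q_3$ span $\Pi$, and $\Pi$ contains no red or blue line.*
* *Each of $V_4,V_5$ is the cone over $N=\binom{50}{2}$ points of $\mathbb P^2$ with no three collinear. Any $N-1$ of these points lie on a unique curve of degree $48$, which is smooth and misses the remaining point.*

**(C2)** *Deform each red line and each isolated blue line to a line over $R$, so that lines which meet continue to meet. Then some $h\in\mathrm{PGL}_4(R)$ with $h\equiv1\pmod s$ makes all these lines constant.*

**(C3)** *Each line $T$ of a cone lies on two smooth quadrics which are transversal at the general point of $T$. Each of these quadrics contains $N+2$ red lines meeting $T$.*

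**(C4)** *There are smooth quadrics $Q_1,\dots,Q_7,Q'_1,\dots,Q'_7$ and integers $m$ and $b=200m$ such that:*

* *No point lies on four of the $Q_i$, and no plane is tangent to four of them.*
* *One ruling of $Q_i$ contains $b+1$ isolated blue lines, called its rungs. They lie on none of the other thirteen quadrics. No line of a cone lies on any of the fourteen quadrics.*
* *Call a red or blue line ordinary if it is neither a rung nor a red line on some $Q_i'$. There are at most $(m-43)/2$ ordinary lines.*

Fix such a configuration and an integer $e\ge2$. Let $U$ be the set of plane curves $D\subset\Pi$ of degree $e$ that pass through $q_1,q_2,q_3$, are smooth there, and meet $A\cup B$ nowhere else. It is a nonempty open subset of a linear system. Its members may be reducible or nonreduced.

Recall that the cubics through six points as in (C1) embed the blow-up of $\mathbb P^2$ at these points [H5, V.4.7]. For $i\le3$, the ideal of $V_i$ therefore contains a cubic not vanishing on the tangent line of $D$ at $q_i$. This ideal lies in $\mathfrak m_{q_i}^3$, so $D\cap V_i$ has length $3$. It follows that the curves $B\cup D$ form a flat family over $U$.

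Let $\mathbf a=(a_1,\dots,a_k)$ be integers with $a_j\ge3$. Define $Z_{\mathbf a}$ to be the set of curves $C$ that contain $B\cup D$ for some $D\in U$ and satisfy
$$\mathcal I_{B\cup D}/\mathcal I_C=\bigoplus_j\mathcal P_j ,$$
where $\mathcal P_j$ is supported on $A_j$ and $\chi(\mathcal P_j(n))=2n+a_j$. Thus $C$ is the union of $B$, $D$ and a double structure on each red line. Its degree and genus are
$$d=e+\deg B+2k,\qquad g=\binom{e-1}{2}-\chi(\mathcal O_B)+9-\sum_j a_j. \tag{2.1}$$
Put $H_{\mathbf a}=\mathrm{PGL}_4\cdot Z_{\mathbf a}\subset H_{d,g}$. By Chevalley's theorem this set is constructible. We will prove that it is open and closed.

**Lemma 2.2.** *The set $H_{\mathbf a}$ is nonempty. It is disjoint from $H_{\mathbf a'}$ unless $\mathbf a'$ is a permutation of $\mathbf a$.*

*Proof.* Suppose $A_j$ meets $B$ in $n_j$ points. A surjection from the conormal bundle $\mathcal O(-1)^2$ of $A_j$ onto $\mathcal O(a_j+n_j-2)$ defines a double line with Euler characteristic $a_j+n_j$. For a general surjection, this double line meets $B$ in $n_j$ reduced points. The union of these double lines with $B\cup D$ lies in $Z_{\mathbf a}$.

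For $C\in Z_{\mathbf a}$, the points $q_1,q_2,q_3$ are the only points where $C$ is reduced, has embedding dimension three and has exactly seven branches. So $C$ determines $\Pi$. The red lines are the supports of the nonreduced components outside $\Pi$, and $B\cup D$ is the union of the other primary components. Hence the unordered collection of the $a_j$ is a projective invariant of $C$. ∎

## 3. Two lemmas on families

The first lemma is a form of Hartshorne's connectedness principle [H1].

**Lemma 3.1.** *Let $\mathbf C$ be a family. Divide the primary components of $C_K$ into two groups, with closures $\mathbf X$ and $\mathbf Y$. Then no closed point is an associated point of $\mathbf X\cap\mathbf Y$.*

*Proof.* There is an exact sequence
$$0\to\mathcal O_{\mathbf C}\to\mathcal O_{\mathbf X}\oplus\mathcal O_{\mathbf Y}\to\mathcal O_{\mathbf X\cap\mathbf Y}\to0 .$$
At a closed point, the first term has depth $2$ and the second has depth at least $1$. So the third has depth at least $1$. ∎

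**Lemma 3.2.** *Let $E\subset C$ be curves, and let $A=A_1\cup\dots\cup A_k$ be a union of disjoint lines meeting $E$ in finitely many smooth points of $E$. Suppose $\mathcal I_E/\mathcal I_C=\bigoplus\mathcal P_j$, where $\mathcal P_j$ is supported on $A_j$ and $\chi(\mathcal P_j(n))=2n+a_j$ with $a_j\ge3$.*

*Let $\mathbf C$ be a family with special fibre $C$. After base change, there are lines $\mathbf A_j$ over $R$ deforming $A_j$ and a family $\mathbf E\subset\mathbf C$ with special fibre $E$ such that:*

1. *$C_K$ is the union of $E_K$ and a double structure on each $A_{j,K}$;*
2. *each point of $A_j\cap E$ lifts to an $R$-point of $\mathbf A_j\cap\mathbf E$.*

*Proof.* After base change, the components of $C_K$ are geometrically irreducible. Consider a nonreduced primary component whose closure meets $A$. Its limit is connected and consists of nonreduced components of $C$. The components of $E$ that meet $A$ are reduced, so the limit is supported on a single $A_j$. As $A_j$ has multiplicity two in $C$, the component is a double line.

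Let $J$ be the set of indices $j$ that do not arise in this way. Let $\mathbf X$ be the closure of the union of all primary components other than these double lines. It is reduced near $A$, and it equals $\mathbf C$ near each closed point outside $A$. Its special fibre contains the curve with structure sheaf $\mathcal O_C/\bigoplus_{j\notin J}\mathcal P_j$ and has the same degree. Hence
$$\chi(\mathcal O_{X_K})\ge\chi(\mathcal O_E)+\sum_{j\in J}a_j\ge\chi(\mathcal O_E)+3|J|. \tag{3.1}$$

To bound $\chi(\mathcal O_{X_K})$ from above, we partially normalize $\mathbf X$. After base change, the normalization of $\mathbf X_{\rm red}$ has reduced special fibre. (In characteristic zero it suffices to take a root of $s$ whose order is divisible by all the multiplicities.) Define a finite $\mathcal O_{\mathbf X}$-algebra $\mathcal O'$ as follows. Outside $A$ it is $\mathcal O_{\mathbf X}$. Near $A$ it consists of the functions on the normalization whose restriction over $\mathbf X\setminus A$ lies in $\mathcal O_{\mathbf X}$. Then $\mathbf X'=\operatorname{Spec}\mathcal O'$ is flat and projective over $R$, with generic fibre $X_K$.

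The special fibre $X'_0$ is reduced over a neighbourhood of $A$. Indeed, suppose $f\in\mathcal O'$ is nilpotent modulo $s$. Then $f/s$ is regular on the normalization. It is also regular on $\mathbf X\setminus A$, since $E$ is reduced near $A$. So $f/s\in\mathcal O'$.

The closure of $E\setminus A$ in $X_0'$ maps isomorphically to $E$, because $E$ is smooth along $E\cap A$. The other components of $X_0'$ form a reduced one-dimensional scheme $Z$ of degree $2|J|$, so there are at most $2|J|$ of them. Therefore
$$\chi(\mathcal O_{X_K})=\chi(\mathcal O_{X'_0})\le\chi(\mathcal O_E)+\chi(\mathcal O_Z)\le\chi(\mathcal O_E)+2|J|.$$
With (3.1) this gives $J=\emptyset$.

Put $\mathbf E=\mathbf X$. Its special fibre is $E$, except possibly at points $p\in E\cap A$. Let $z$ be a local function restricting to a uniformizer of $E$ at $p$. The completed local ring of $\mathbf E$ at $p$ is reduced and equidimensional. It is therefore finite and torsion-free over $\mathbb C[[s,z]]$, of rank one, and so equals $\mathbb C[[s,z]]$. Thus the special fibre is $E$ everywhere.

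By Lemma 3.1, $p$ is not an isolated point of $\mathbf A_j\cap\mathbf E$. This intersection contains no curve of the special fibre, so (2) holds after base change. ∎

## 4. Openness

**Proposition 4.1.** *The set $H_{\mathbf a}$ is open in $H_{d,g}$.*

*Proof.* Let $\mathbf C$ be a family with special fibre in $Z_{\mathbf a}$. Apply Lemma 3.2 with $E=B\cup D$. Since $R$ is complete, the connected components of $\mathbf E$ correspond to those of $E$. In particular, the isolated blue lines deform as lines. By (C2) we may assume that they and the $\mathbf A_j$ are constant.

Let $W$ be one of the other connected components of $E$, namely $V_4$, $V_5$ or $D\cup V_1\cup V_2\cup V_3$. Let $\mathbf W$ be the corresponding part of $\mathbf E$. Call a deformation of $W$ *standard* if it is constant in the first two cases, or of the form $\mathbf D\cup V_1\cup V_2\cup V_3$ with $\mathbf D\in U(R)$ in the third. We show that $\mathbf W$ is standard by successive approximation.

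Suppose $\mathbf W$ agrees modulo $s^n$ with a standard deformation $\mathbf W'$, where $n\ge1$. Their difference modulo $s^{n+1}$ is a homomorphism $\varphi:\mathcal I_W\to\mathcal O_W$. Explicitly, if $G'\in\mathcal I_{\mathbf W'}$ lifts $G\in\mathcal I_W$, then $G'|_{\mathbf W}\equiv s^n\varphi(G)\pmod{s^{n+1}}$.

*The cones do not move.* Let $T$ be a line of a cone in $W$, and let $Q$ be the equation of one of the quadrics in (C3). Choose a constant form $F$ of degree at most $N-1$ that does not vanish on $T$, but vanishes on the other blue lines of $W$ and, in the third case, on $\Pi$. A product of linear forms will do.

The form $QF$ vanishes on $\mathbf W'$ and on $N+2$ red lines meeting $T$. Evaluate it at the $R$-points given by Lemma 3.2(2). We find that $\varphi(QF)|_T$ has $N+2$ distinct zeros. Its degree is at most $N+1$, so it is zero. The two choices of $QF$ generate $\mathcal I_W$ at the generic point of $T$, so $\varphi$ vanishes there. If $W$ is $V_4$ or $V_5$, it follows that $\varphi=0$.

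*The plane does not move.* In the third case, let $l=f=0$ be equations of $D$, with $l$ defining $\Pi$. On $D\setminus\{q_1,q_2,q_3\}$ we have sections $\xi=\varphi(l)$ of $\mathcal O_D(1)$ and $\psi=\varphi(f)$ of $\mathcal O_D(e)$. We claim that they extend across each $q_i$ and vanish there.

Use affine coordinates centred at $q_i$. Write $V=V_i$, and let $v\ne0$ be a tangent vector of $D$ at $q_i$. Choose a homogeneous cubic $F\in I_V$ with $F(v)\ne0$, so that $F|_D$ has order $3$. By the previous step, $\varphi$ takes values in $\mathcal I_V/\mathcal I_W$. So every value of $\varphi$ has order at least $3$ on $D$. Applying this to $Fl$ and $Ff$ shows that $\xi$ and $\psi$ are regular at $q_i$.

Choose a local vector field $\partial$ with $\partial l=\xi$ and $\partial f=\psi$ on $D$, and let $\partial_0$ be its value at $q_i$. Then $\varphi(G)|_D=(\partial G)|_D$ for all $G\in\mathcal I_W$.

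Let $G_3\in I_V$ be any homogeneous cubic with $G_3(v)=0$. There is $u\in\mathfrak m_{q_i}$ such that $G=G_3-uF$ vanishes on $D$, so $G\in\mathcal I_W$. Since $(\partial G)|_D$ has order at least $3$, its coefficient of order two, $(\partial_0G_3)(v)$, is zero. The cubics through the six points separate tangent directions at $[v]$, so $\partial_0$ is proportional to $v$. This proves the claim.

As $D$ is a plane curve, $\xi$ and $\psi$ come from forms on $\Pi$. The linear form $\xi$ vanishes at three non-collinear points, so $\xi=0$. Subtract $s^n\psi$ from the equation of $\mathbf D$. The result is again a standard deformation. Its difference from $\mathbf W$ modulo $s^{n+1}$ vanishes at every generic point of $W$, hence everywhere.

Letting $n\to\infty$, we obtain $\mathbf E=B\cup\mathbf D$ with $\mathbf D\in U(R)$. The kernel of $\mathcal O_{\mathbf C}\to\mathcal O_{\mathbf E}$ is flat. It is a direct sum of sheaves supported on the $\mathbf A_j$, with special fibres $\mathcal P_j$. So $C_K$ lies in $Z_{\mathbf a}$. ∎

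## 5. The configuration cannot degenerate

**Proposition 5.1.** *Let $C$ be a curve over $K$ that is the union of $B$, some $D\in U(K)$, and a double structure on each red line. Let $h\in\mathrm{PGL}_4(K)$. If $hC$ is the generic fibre of a family $\mathbf C$, then $h\in\mathrm{PGL}_4(R)$.*

The proof occupies this section.

### Coordinates

Identify the generic fibre with $C$ by means of $h$. Then $\mathbf C$ is the closure of $C$ in the projective space of the lattice $\Lambda'=h^{-1}\Lambda$, where $\Lambda=R^4$. Rescale $\Lambda'$ and apply the elementary divisor theorem. We obtain a basis $x,y,z,w$ of $\Lambda^\vee$ and integers $\alpha,\beta,\gamma\ge0$ such that
$$x'=s^{\alpha+\beta+\gamma}x,\qquad y'=s^{\beta+\gamma}y,\qquad z'=s^\gamma z,\qquad w'=w$$
is a basis of $\Lambda'^\vee$. Put $\eta=\beta+\gamma$. We must show that $\alpha=\eta=0$.

Reduction modulo $s$ will refer to $\Lambda$. Let $P$ and $H$ be the point and the plane of $\mathbb P^3_{\mathbb C}$ obtained by reducing $\{y=z=w=0\}$ and $\{w=0\}$.

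For a form $F$ over $K$, let $\nu(F)$ be the least valuation of its coefficients in $x',y',z',w'$. Call $F$ *integral* if $\nu(F)\ge0$. For $F\in R[x,y,z,w]$ we have
$$\nu(F)\ge-\alpha\deg_xF-\beta\deg_{x,y}F-\gamma\deg F, \tag{5.1}$$
where $\deg_{x,y}$ is the total degree in $x$ and $y$.

### Restriction to a blue line

Let $T$ be a rung or a line of $V_4\cup V_5$, with $P\notin T$. We also view $T$ as a subspace of $K^4$. The forms $y,z,w$ generate the dual of $T\cap\Lambda$, so
$$T\cap\Lambda\subset T\cap\Lambda'\subset s^{-\eta}(T\cap\Lambda). \tag{5.2}$$
For a form $F$ not vanishing on $T$, put
$$\nu_T(F)=\min_{p\in T\cap\Lambda'}\operatorname{val}F(p),\qquad \operatorname{cost}(F)=\nu_T(F)-\nu(F).$$
The number $\nu_T(F)$ is the least valuation of a coefficient of $F|_T$ with respect to a basis of $T\cap\Lambda'$. By Gauss's lemma, cost is additive on products. It is unchanged when $F$ is multiplied by a scalar.

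Let $Y$ be the union of the primary components of $C$ other than $T$. Let $\mathbf Y$ and $\mathbf T\cong\mathbb P^1_R$ be the closures in $\mathbf C$. By Lemma 3.1, $\mathbf Y\cap\mathbf T$ is a Cartier divisor on the regular surface $\mathbf T$. This is the only use, in this section, of the hypothesis that the special fibre has no embedded points.

Write the equation of this divisor as $s^c\delta$, where $\delta$ is a binary form defining $Y\cap T$ and $\nu_T(\delta)=0$. We obtain two facts.

**(a)** If $F\in I_Y$ does not vanish on $T$, then $c\le\operatorname{cost}(F)$.

**(b)** For each primitive vector $p\in T\cap\Lambda'$, there is an integral form $F\in I_Y$ with $F|_T=s^c\delta u$, where $u$ is a binary form and $u(p)$ is a unit.

The zeros of $\delta$ are constant points. So, up to a unit, $\delta$ is a product of factors $\lambda'=s^{-\nu_T(\lambda)}\lambda$, with $\lambda$ a constant linear form on $T$. Let $p\in T\cap\Lambda$ be nonzero, and let $p'$ be a multiple of $p$ that is primitive in $\Lambda'$. Then (5.2) gives
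$$\operatorname{val}\lambda'(p')\le\operatorname{val}\lambda(p)+\eta. \tag{5.3}$$

### A form of small cost

For each ordinary line $L\ne T$ we choose a linear form $\lambda_L\in\Lambda^\vee$ that vanishes on $L$ and whose reduction does not vanish on $T$.

Suppose $L$ is not in the plane spanned by $P$ and $T$. Then we take a primitive $R$-linear combination of $y,z,w$ vanishing on $L$. Its reduction vanishes on $P$ and $L$, hence not on $T$. If $L$ lies in that plane, we take any suitable constant form. By (C1), the second case occurs for at most one red line and at most one blue line.

Let $F_0$ be the product of the following forms:

* the equations of $\Pi$ and of those $Q_i$ that do not contain $T$;
* the squares of the equations of the $Q_i'$;
* $\lambda_L$ for each ordinary blue line $L\neq T$, and $\lambda_L^2$ for each ordinary red line $L$.

The first two items have total degree at most $43$. Hence $\deg F_0\le m$ and $\deg_xF_0\le46$. The reduction of $F_0$ does not vanish on $T$, so $\nu_T(F_0)\le0$.

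The ideal of any double structure on a line $L$ contains $I_L^2$. Therefore $F_0$ lies in the ideal of every primary component of $Y$, with one exception: if $T$ is a rung of $Q_i$, it need not vanish on the other rungs of $Q_i$. Those rungs are disjoint from $T$, so in all cases $\delta$ divides $F_0|_T$ over $K$. Using (5.1), we conclude that
$$\operatorname{cost}(F_0)\le46\alpha+m\eta,\qquad\deg\delta\le m. \tag{5.4}$$

### Step 1: the large cones give $\alpha\le(2m+1)\eta$

One of $V_4,V_5$ misses $P$. Let $T$ be one of its lines and $q$ its vertex. Here $F_0\in I_Y$, so $c\le46\alpha+m\eta$.

Let $G$ be the constant form of degree $48$ defining the cone with vertex $q$ through the other $N-1$ lines. This surface is smooth away from $q$, so its multiplicity at $P$ is at most one. Hence some monomial divisible by $x^{47}$ has a unit coefficient in $G$. This gives $\nu(G)\le-47(\alpha+\eta)$. By (5.2), $\nu_T(G)\ge-48\eta$. Therefore
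$$\operatorname{cost}(G)\ge47\alpha-\eta. \tag{5.5}$$

Choose a basis $p_0,\dots,p_3$ of $\Lambda'$ such that $p_0$ represents $q$ and $p_0,p_1$ span $T\cap\Lambda'$. Let $t_0,\dots,t_3$ be the dual coordinates. Write a form $F\in I_Y$ of degree $n$ as $\sum_i t_0^{n-i}F^{(i)}(t_1,t_2,t_3)$, with $F^{(i)}$ homogeneous of degree $i$. Each $F^{(i)}$ vanishes on the other $N-1$ lines. By (C1), $F^{(i)}=0$ for $i<48$, and $F^{(48)}=\kappa G$ for some $\kappa\in K$.

Since $G\in\mathcal I_Y$ near $q$, it follows that $\delta=t_1^{48}\delta_1$ with $\delta_1(p_0)\ne0$. Apply (5.3) to a constant vector representing $q$. This gives $\operatorname{val}\delta_1(p_0)\le m\eta$.

Now take $F$ as in (b), for $p=p_0$. Comparing coefficients of $t_0^{n-48}t_1^{48}$ in $F|_T$ gives $\nu_T(\kappa G)=c+\operatorname{val}\delta_1(p_0)$. Since $F$ is integral, so is $\kappa G$. Thus
$$\operatorname{cost}(G)\le\nu_T(\kappa G)\le46\alpha+2m\eta .$$
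With (5.5) this yields
$$\alpha\le(2m+1)\eta. \tag{5.6}$$

### Step 2: the rungs give $\eta=0$

By (C4), there is a quadric $Q$ among $Q_1,\dots,Q_7$ that misses $P$ and is not tangent to $H$. We may take its equation $Q\in R[x,y,z,w]$ to be monic in $x$. After base change,
$$Q\equiv(x-\rho_1y)(x-\rho_2y)\pmod{(z,w)},\qquad\rho_1,\rho_2\in R .$$
Put $o_i=(\rho_i,1,0,0)$. These are $R$-points of $Q$, possibly equal.

Identify $Q$ with $\mathbb P^1\times\mathbb P^1$ over $\mathbb C$, with affine coordinates $(\sigma,\tau)$, so that the rungs are the lines $\sigma=\sigma_j$ for $0\le j\le b$. Choose $\tau$ so that $\tau_i:=\tau(o_i)$ lies in $R$ for $i=1,2$, and so that $\tau$ is finite at every point where a rung meets a red line.

Put $\tau_0=\tau_1+\theta s^\beta$ with $\theta\in\mathbb C$ general. Then
$$\operatorname{val}(\tau_0-\tau')\le\beta \tag{5.7}$$
for each value $\tau'$ of $\tau$ at a point where a rung meets a red line.

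For $i=0,1,2$, let $\ell_i$ be the line $\tau=\tau_i$. As $H$ contains no line of $Q$, the reduction of $\ell_i$ meets $H$ in a single point. Choose a rung $T$ missing these three points, and number the rungs so that $T$ is $\sigma=\sigma_0$. From now on $Y,c,\delta,F_0$ refer to this $T$.

*An upper bound for $c$.* For $i=1,2$, let $h_{j,i}\in\Lambda^\vee$ be the linear form corresponding to the bilinear form $(\sigma-\sigma_j)(\tau-\tau_i)$ on $Q$. It vanishes at $o_i$. So modulo $(z,w)$ it is an $R$-multiple of $x-\rho_iy$. Hence for $1\le j\le b/2$ there is $\kappa_j\in R$ with
$$h_{2j-1,1}\,h_{2j,2}-\kappa_jQ\in(z,w).$$

Multiply these $b/2$ quadratic forms. Let $F_1$ be the remainder of the product on division by $Q$ as a polynomial in $x$. Division by $Q$ does not raise $\deg_{x,y}$, so
$$\deg F_1=b,\qquad\deg_{x,y}F_1\le b/2,\qquad\deg_xF_1\le1 .$$
The form $F_1$ vanishes on every rung of $Q$ except $T$. On $T$ it is a nonzero constant times $\big((\tau-\tau_1)(\tau-\tau_2)\big)^{b/2}$.

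Let $p_\infty\in T\cap\Lambda$ be a primitive vector with $w(p_\infty)=0$. By the choice of $T$, the value $F_1(p_\infty)$ is a unit. Since $s^{-\gamma}p_\infty\in\Lambda'$, we get $\nu_T(F_1)\le-b\gamma$. By (5.1), $\operatorname{cost}(F_1)\le\alpha+b\beta/2$. As $F_0F_1\in I_Y$, fact (a) and (5.4) give
$$c\le47\alpha+m\eta+\tfrac b2\eta. \tag{5.8}$$

*A lower bound for $c$.* Let $p_j$ be the point where $\ell_0$ meets the $j$-th rung. For all $j$ with at most one exception, and in particular for $j=0$, we can represent $p_j$ by a vector of $\Lambda$ with $w=1$. Discard the exceptional index, if there is one.

Both $z$ and $w$ vanish at $o_1\in\ell_1$, and the reduction of $\ell_1$ is not in $H$. So $z=\zeta w$ on $\ell_1$ for some $\zeta\in R$. Since $\tau_0\equiv\tau_1\pmod{s^\beta}$, we have $z(p_j)\equiv\zeta\pmod{s^\beta}$. Consequently, in the affine coordinates $(x',y',z')$, all the $p_j$ lie in $R^3$ and are congruent to one another modulo $s^\eta$.

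In these coordinates, parametrize $\ell_0$ as $p_0+tv$ with $v\in R^3$ primitive. Take $F$ as in (b), for $p=p_0$. The polynomial $F(p_0+tv)\in R[t]$ has at least $b-1$ distinct roots in $s^\eta R$, coming from the $p_j$ with $j\ne0$. Hence
$$c+\operatorname{val}\delta(p_0)=\operatorname{val}F(p_0)\ge(b-1)\eta .$$
By (5.3), (5.4) and (5.7), $\operatorname{val}\delta(p_0)\le m(\beta+\eta)\le2m\eta$.

Combining these estimates with (5.8) and (5.6), we obtain
$$(b-1)\eta\le\Big(47(2m+1)+3m+\frac b2\Big)\eta .$$
Since $b=200m$, this says $(3m-48)\eta\le0$. As $m\ge43$, we get $\eta=0$. Then $\alpha=0$ by (5.6). This proves Proposition 5.1. ∎

## 6. Proof of the Theorem

**Proposition 6.1.** *The set $H_{\mathbf a}$ is closed in $H_{d,g}$.*

*Proof.* Let $\mathbf C$ be a family with generic fibre in $H_{\mathbf a}$. After base change, Proposition 5.1 lets us assume that $C_K$ lies in $Z_{\mathbf a}$, with plane curve $D_K\in U(K)$. Let $\mathbf D$ be the closure of $D_K$, with special fibre $D_0\subset\Pi$. Let $\mathbf Y$ be the closure of the union of the other primary components.

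The intersection $\mathbf D\cap\mathbf Y$ contains no curve of the special fibre, since $\Pi$ contains no red or blue line. By Lemma 3.1 it is therefore flat over $R$. So $D_0$ meets $A\cup B$ only at $q_1,q_2,q_3$, and each $D_0\cap V_i$ has length $3$. If $D_0$ were singular at $q_i$, this length would be at least $5$, because $I_{V_i}\subset\mathfrak m_{q_i}^3$. Hence $D_0\in U$.

Thus $B\cup\mathbf D$ is a family with special fibre $B\cup D_0$. Its ideal in $\mathcal O_{\mathbf C}$ is flat, and is a direct sum of sheaves supported on the red lines. Each summand has constant Hilbert polynomial, so the special fibre of $\mathbf C$ lies in $Z_{\mathbf a}$. ∎

*Proof of the Theorem.* Choose the configuration with $k\ge t+2$. Put
$$d_1=\deg B+2k,\qquad\kappa=\chi(\mathcal O_B)-9+3k.$$
Choose $r\ge1$ with $\binom r2-\kappa\ge(k!)^2$, and put $d_0=d_1+1+r$.

Let $d\ge d_0$ and $\Delta=\binom{d-d_0}2-g\ge0$. Take $e=d-d_1$. By (2.1), $H_{\mathbf a}$ lies in $H_{d,g}$ exactly when $\sum(a_j-3)=M$, where
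$$M=\binom{d-d_0+r}{2}-\kappa-g\ \ge\ \Delta+(k!)^2 .$$
Up to permutation, the number of such $\mathbf a$ is at least
$$\frac1{k!}\binom{M+k-1}{k-1}\ge\frac{M^{k-1}}{(k!)^2}\ge M^t\ge(\Delta+2)^t .$$
By Lemma 2.2 and Propositions 4.1 and 6.1, the corresponding sets $H_{\mathbf a}$ are nonempty, pairwise disjoint, open and closed. ∎

## 7. Construction of the configuration

It remains to prove Proposition 2.1. Rigidity comes from a construction of von Staudt type. The difficulty is to keep lines of the same colour disjoint. For the blue lines we use the twistor fibration, and for the red lines a counting argument.

### 7.1. Real lines and circles

For $X\in M_2(\mathbb C)$, let $L_X\subset\mathbb P^3=\mathbb P(\mathbb C^2\oplus\mathbb C^2)$ be the graph of $X$. Let $\infty$ denote the line $\mathbb P(0\oplus\mathbb C^2)$. The Plücker embedding sends $L_X$ to $(1:X:\det X)$ and $\infty$ to $(0:0:1)$, on the Klein quadric $x_0x_5=\det X$. Two lines meet if and only if they are orthogonal with respect to this quadric.

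A *regulus* $\Gamma$ is a ruling of a smooth quadric surface, or equivalently a smooth plane section of the Klein quadric. Three pairwise skew lines span a unique regulus. The opposite ruling is denoted $\Gamma^\perp$. A line not belonging to $\Gamma$ meets one or two members of $\Gamma^\perp$.

View the quaternions $\mathbb H$ as the matrices $\left(\begin{smallmatrix}u&-\bar v\\v&\bar u\end{smallmatrix}\right)$, and let $\mathbb H_{\mathbb Q}$ be those with $u,v\in\mathbb Q(i)$. Give Plücker space the rational structure $\mathbb Q\oplus\mathbb H_{\mathbb Q}\oplus\mathbb Q$. The words *real*, *rational* and *conjugate* refer to this structure. Over $\mathbb Q(i)$ it agrees with the usual one.

On $\mathbb H$ the determinant is the squared Euclidean norm. So the real lines are pairwise disjoint, and we identify them with the points of $S^4=\mathbb H\cup\{\infty\}$. They are the fibres of the twistor map $\pi:\mathbb P^3\to S^4$. A non-real line $T$ is skew to its conjugate $\bar T$, because the Klein quadric contains no real projective line. Also $\pi(T)=\pi(\bar T)$.

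A *circle* is a regulus defined over $\mathbb Q$ that has a rational member. Its real members form a round circle in $S^4$, in which the rational members are dense. A circle is *straight* if it contains $\infty$. Its other real members then form an affine line in $\mathbb H$.

### 7.2. Cones and ladders

Fix twelve disjoint closed balls in $\mathbb H$.

For $i=1,\dots,5$, choose a general $\mathbb Q(i)$-point $q_i$ over the interior of the $i$-th ball. Form $V_i$ from general $\mathbb Q(i)$-lines through $q_i$, close enough to the fibre of $\pi$ through $q_i$ that $\pi(V_i)$ lies in the ball. We may assume that the cones are as in (C1), and that the plane $\Pi$ through $q_1,q_2,q_3$ contains neither $\infty$ nor a line of a cone.

Next consider the lines
$$B(\tau)=L_{\operatorname{diag}(\tau,\tau)},\qquad A(\tau)=L_{\operatorname{diag}(\tau,\tau+1)}.$$
Together with $\infty$, they form rulings of smooth quadrics $Q$ and $Q'$ respectively. The line $A(\tau)$ meets $B(\tau')$ exactly when $\tau'\in\{\tau,\tau+1\}$. These intersection points all lie on two fixed lines of the opposite ruling of $Q'$. Choose three other $\mathbb Q(i)$-lines in that opposite ruling and call them *rails*. They meet every $A(\tau)$ and no $B(\tau)$.

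The rails and the lines $A(\tau),B(\tau)$ with $\tau\in\mathbb R$ form a *ladder*. Its image under $\pi$ lies in the union of three 2-spheres and the closed tube of radius $1/2$ about the real axis. In particular, this image is not dense in $S^4$. So a nonempty open set of elements of $\mathrm{GL}_2(\mathbb H)$ moves it into any given ball. The elements of $\mathrm{GL}_2(\mathbb H_{\mathbb Q})$ in such an open set are Zariski dense in $\mathrm{GL}_4(\mathbb C)$.

We may therefore place seven general rational translates of the ladder over the remaining seven balls. Call their quadrics $Q_i,Q_i'$, and keep the notation $A(\tau),B(\tau)$ within each ladder. By generality:

* no point lies on four of the $Q_i$, and no plane is tangent to four of them;
* quadrics from different ladders have no line in common;
* none of the fourteen quadrics contains a line of a cone or is tangent to $\Pi$.

Call a circle *clear* if it contains none of the lines $A(\tau)$, $\tau\in\mathbb R$, of the seven ladders. The ruling of $Q_i$ containing the $B(\tau)$ is a clear circle.

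Each line $A(\tau)$ is non-real. Together with its conjugate and $\infty$, it spans a regulus whose real members other than $\infty$ form an affine line in $\mathbb H$. Call this affine line its *axis*. For $\tau\in\mathbb R$ the axes form a one-parameter semialgebraic family, so their union is nowhere dense.

Choose a closed 4-simplex $\Omega\subset\mathbb H$ with rational vertices that is disjoint from the balls and from the axes. Choose it also so that no real line over $\Omega$ lies in $\Pi$. This excludes at most one point. We record three facts.

**(i)** *Every straight circle meeting $\Omega$ is clear.* Indeed, a circle containing $A(\tau)$ also contains its conjugate, so a straight one would be an axis.

**(ii)** *Rational planes containing no axis are dense among the affine planes in $\mathbb H$, and every circle in such a plane is clear.* The planes containing an axis form a semialgebraic set of dimension at most $3$ in a space of dimension $6$. If a circle in a plane contains $A(\tau)$, then the Plücker span of the plane contains $A(\tau)$, its conjugate and $\infty$, so the plane contains the axis.

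**(iii)** *Let $T$ be a line of a cone, a rail, or one of the lines $B(0),B(1),B(2)$ of a ladder. Then $T$ lies on two clear circles, each containing three rational points of $\Omega$, whose quadrics are transversal at the general point of $T$.*

To prove (iii), put $T'=\bar T$ if $T$ is non-real and $T'=\infty$ otherwise. Neither $T$ nor $T'$ is a line $A(\tau)$. For a rail this holds because, in the original ladder, rails and their conjugates meet $\infty$ while the $A(\tau)$ do not.

For a rational point $Y$ in the interior of $\Omega$, the lines $T,T',Y$ span a circle. If this circle is not clear, it is spanned by $T,T'$ and some $A(\tau)$. The points $Y$ for which this happens lie in a semialgebraic set of dimension at most $2$. So we can choose two distinct clear circles of this form.

In coordinates with $T=L_0$ and $T'=\infty$, the two circles consist of $\infty$ and the lines $L_{\tau M_1}$, respectively $L_{\tau M_2}$. Here $M_1,M_2$ are non-proportional invertible matrices. The quadrics are transversal at $(\xi,0)$ whenever $M_1\xi$ and $M_2\xi$ are independent, which holds for general $\xi$. This proves (iii).

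### 7.3. Rigid skeletons

A *skeleton* $(S,\mathcal G)$ consists of a finite set $S$ of pairwise skew lines and a finite set $\mathcal G$ of clear circles, each containing at least three members of $S$.

A *deformation* of it consists of lines $Y_R$ and reguli $\Gamma_R$ over $R$, reducing to the given ones, such that $Y_R\in\Gamma_R$ whenever $Y\in\Gamma$. The skeleton is *rigid* if every deformation is made constant by some $h\in\mathrm{PGL}_4(R)$ with $h\equiv1\pmod s$. The following two *moves* preserve rigidity:

* adding a clear circle through three members of $S$;
* adding a line, skew to the members of $S$, that lies on two circles of $\mathcal G$.

**Lemma 7.1.** *Every finite set of rational points of $\Omega$ is contained in a rigid skeleton with $S\subset\Omega\cup\{\infty\}$.*

*Proof.* We always include $\infty$ in $S$, and normalize deformations so that $\infty$ is constant. Project the Klein quadric from $\infty$ to $\mathbb P^4=\mathbb P(\mathbb C\oplus M_2(\mathbb C))$. The other $Y_R$ become $R$-points of $\mathbb P^4$, and deformations of straight circles become lines.

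*Projective rigidity.* We first arrange that in every deformation there is $\phi\in\mathrm{PGL}_5(R)$, with $\phi\equiv1\pmod s$, such that $Y_R=\phi(Y)$ for all $Y\in S\setminus\{\infty\}$.

Let $u_0,\dots,u_4$ be the vertices of $\Omega$, written as vectors $(1,X)$. The rational points of $\Omega$ are the points $[v]$, where $v=\sum v_iu_i\ne0$ and the $v_i$ are non-negative integers. Start with the points $u_I=\sum_{i\in I}u_i$, for $\emptyset\neq I\subset\{0,\dots,4\}$, and all straight circles joining two of them.

After applying a unique $\phi^{-1}$, the frame $u_0,\dots,u_4,\sum u_i$ is constant. By induction on $|I|$, the deformation of $[u_I]$ lies in the span of the $u_i$ with $i\in I$. For proper $I$, it is collinear with $\sum u_i$ and the deformation of $[u_{I^c}]$. Hence it is constant.

Every other $[v]$ is obtained by repeatedly intersecting lines that join points already obtained, without leaving $\Omega$. We check this by induction on $\sum v_i$, writing $\langle\ ,\ \rangle$ for the line joining two points.

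* If $v$ has at least three nonzero coordinates, including $v_i$ and $v_j$, then
$$[v]=\langle u_i,v-u_i\rangle\cap\langle u_j,v-u_j\rangle.$$
* If its nonzero coordinates are exactly $v_i$ and $v_j$, choose a third index $l$. Then
$$[v+u_l]=\langle v-u_i,u_i+u_l\rangle\cap\langle v-u_j,u_j+u_l\rangle,\qquad[v]=\langle u_i,u_j\rangle\cap\langle u_l,v+u_l\rangle .$$

In each case the two lines are distinct. All the circles used are clear by (i). So we can include any finite set of rational points of $\Omega$ and keep projective rigidity.

*Conformal rigidity.* Let $\Sigma=\{x_0=\det X=0\}\subset\mathbb P^4$. Take a rational plane $\Theta$ as in (ii) meeting the interior of $\Omega$. Its complexification meets $\Sigma$ in its two circular points at infinity. Choose two non-concentric circles $\Gamma_1,\Gamma_2$ with real loci in $\Theta\cap\Omega$. As conics in $\Theta$, they meet transversally at the circular points. Include five rational points of each in $S$, and include both circles in $\mathcal G$.

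The deformation of $\Gamma_i$ projects to a conic through five points of $\phi(\Gamma_i)$, hence to $\phi(\Gamma_i)$. It lies on the Klein quadric, so $\phi(\Gamma_i)$ meets $\{x_0=0\}$ inside $\Sigma$. Thus both conics $\phi(\Gamma_i)$ pass through the two $R$-points of $\phi(\Theta)\cap\Sigma$. By transversality, these $R$-points are the images under $\phi$ of the circular points of $\Theta$. So $\phi$ maps those circular points into $\Sigma$.

Every point of $\Sigma$ is a circular point of a real plane meeting the interior of $\Omega$. By (ii), the circular points of our planes $\Theta$ are therefore Zariski dense in $\Sigma$. Use finitely many planes, chosen so that every quadratic form vanishing at their circular points vanishes on $\Sigma$. Then $\phi$ preserves $\Sigma$, so it is an affine similarity of $(M_2,\det)$.

Since $\phi\equiv1\pmod s$, it has the form $X\mapsto MXM'+M''$ with $M,M'\equiv1$ and $M''\equiv0$. Such a map is induced by an element $h\equiv 1$ of $\mathrm{PGL}_4(R)$ fixing the line $\infty$. ∎

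### 7.4. A large supply of rigid lines

For every 3-dimensional subspace of real Plücker space $\mathbb R^6$, there are three non-collinear rational points of $\Omega$ whose Plücker vectors span a complement. This condition is Zariski open on the subspace. By noetherianity, finitely many rational triangles in $\Omega$ serve for all subspaces. Fix such triangles.

For each of them, with vertices $X_0,X_1,X_2$, consider the *net* of points
$$Y(i,j)=\frac{X_0+iX_1+jX_2}{1+i+j},\qquad0\le i,j\le n .$$
Its rows ($j$ fixed), columns ($i$ fixed) and diagonals ($i-j$ fixed) lie on straight circles through $X_1$, $X_2$ and $(X_1+X_2)/2$ respectively.

By Lemma 7.1, there is a rigid skeleton containing $X_1$, $X_2$, $(X_1+X_2)/2$ and the $Y(i,j)$ with $i,j\le1$, for every triangle. We may assume that it also contains three points of each circle chosen in (iii). Using the two moves, add to it:

* the circles chosen in (iii);
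* the rails and the lines $B(0),B(1),B(2)$ of each ladder;
* the ruling of each $Q_i$ that contains the $B(\tau)$.

Nothing so far depends on $n$.

The point $Y(i+1,1)$ is the intersection of row $1$ with the diagonal through $Y(i,0)$. It determines column $i+1$, and hence $Y(i+1,0)$. The rows are obtained symmetrically. So $O(n)$ further moves give a rigid skeleton $(S,\mathcal G)$ such that $|S|+|\mathcal G|=O(n)$ and $\mathcal G$ contains all rows and columns. Any net point can now be added by a single move, with no new circles.

**Lemma 7.2.** *For every circle $\Gamma$, at least $n^2/2$ members of $\Gamma^\perp$ meet a line $Y(i,j)\notin\Gamma$ of one of the nets.*

*Proof.* Choose a triangle whose vertices span $\mathbb R^6$ together with $\Gamma$. Let $W\subset\mathbb R^6$ be the 4-dimensional span of the points of its plane. It meets the real span of $\Gamma$ in dimension one, so at most one point of this net lies on $\Gamma$.

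A line $L\in\Gamma^\perp$ is non-real, since it meets all the real members of $\Gamma$. The real lines meeting $L$ lie in the 4-dimensional real space $\langle L,\bar L\rangle^\perp$. This space contains the real span of $\Gamma$, so it meets $W$ in dimension two. Hence $L$ meets at most two lines of the net. On the other hand, each of the $(n+1)^2$ lines of the net meets some member of $\Gamma^\perp$. ∎

### 7.5. Choice of the lines

Put
$$m=43+2\big(|S|+2N+18+2(N+2)|\mathcal G|\big),\qquad b=200m .$$
Both numbers are $O(n)$. In each ladder, colour $A(0),\dots,A(b-1)$ red and take $B(0),\dots,B(b)$ as the rungs. These red lines are pairwise disjoint, and none of them belongs to a circle of $\mathcal G$.

Next, for each $\Gamma\in\mathcal G$, choose $N+2$ further red lines in $\Gamma^\perp$, one at a time, among the lines given by Lemma 7.2. For each, record a net line outside $\Gamma$ that it meets, and call this its *pin*. We require that each new red line:

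1. is disjoint from all earlier red lines;
2. belongs to no circle of $\mathcal G$;
3. is not a rail or a line of a cone, contains no $q_i$, and does not lie in $\Pi$.

No earlier red line belongs to $\Gamma$, so each excludes at most two candidates under (1). Each circle of $\mathcal G$ differs from $\Gamma^\perp$, which has no real members, so it excludes at most two candidates under (2). Condition (3) excludes a bounded number. In total $O(n)$ candidates are excluded, out of at least $n^2/2$. The choices are therefore possible for all large $n$.

Add the pins to $S$. The skeleton remains rigid. The blue lines are the members of $S$, the rungs, and the lines of the cones.

*Proof of Proposition 2.1.* Lines with disjoint images under $\pi$ are disjoint. Within a ladder, the rails and rungs are pairwise disjoint. With the choices above, this gives (C1).

Property (C3) follows from (iii), since the two circles through $T$ belong to $\mathcal G$. Property (C4) follows from §7.2 and the definition of $m$. Also $k\ge7b$, which tends to infinity with $n$.

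For (C2), take a deformation as in that statement. For each $\Gamma\in\mathcal G$, three of its red lines in $\Gamma^\perp$ deform to pairwise skew lines. Their common transversals form a regulus $\Gamma_R$, which contains the deformation of every member of $S\cap\Gamma$. This is a deformation of the skeleton. By rigidity, we may assume that all members of $S$ are constant.

Each red line chosen in $\Gamma^\perp$ now meets three constant members of $\Gamma$, so it stays in $\Gamma^\perp$. It also meets its constant pin, which meets at most two members of $\Gamma^\perp$. So it is constant.

In a ladder, each rung meets three constant red lines of the opposite ruling of $Q_i$, so it stays in its ruling. Each $A(j)$ meets the three constant rails, so it stays in its ruling of $Q'_i$. Consider the chain
$$B(0),\ A(0),\ B(1),\ A(1),\ \dots,\ A(b-1),\ B(b).$$
Its first member is constant. Each member meets the next, and meets only finitely many lines of the ruling to which the next belongs. By induction, all members are constant. ∎

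This completes the proof of the Theorem.
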